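\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\rw}{rw}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Unions of comparability graphs and\\ the degree of $\chi$-binding polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs of bounded twin-width, rank-width or clique-width are polynomially $\chi$-bounded, but the known bounds on the degree of the polynomial are logarithmic in the width from below and at least exponential from above. We show that the optimal degree is linear in the width. For twin-width $d$ it lies between $d$ and $d+1$, the upper bound holding because every such graph is a union of $d+1$ comparability graphs. The graphs behind the lower bound also determine the smallest $\chi$-binding function for disjointness graphs of grounded segments, and give a cubic lower bound for arbitrary segments.
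\end{abstract}

\tableofcontents

\section{Introduction}

Bounding the chromatic number of a graph in terms of its clique number is a basic problem of structural graph theory. Classes admitting such a bound are called $\chi$-bounded \cite{Gya87}. The bound cannot always be chosen polynomial \cite{BDW24}. When it can, the next question is the degree of the polynomial. We call the infimum of all $e$ such that $\chi(G)=O(\omega(G)^e)$ throughout a class the \emph{$\chi$-exponent} of the class.

This question arises in particular for the standard width parameters of dense graphs. Classes of bounded rank-width, or equivalently of bounded clique-width, were shown to be $\chi$-bounded by Dvo\v{r}\'ak and Kr\'al' \cite{DK12} and polynomially $\chi$-bounded by Bonamy and Pilipczuk \cite{BP20}. For the more general classes of bounded twin-width \cite{TW1}, an exponential bound \cite{TW3} was followed by a quasi-polynomial one \cite{PS23} and then by a polynomial one, due to Bourneuf and Thomass\'e \cite{BT25}. The degrees given by \cite{BP20,BT25} are at least exponential in the width. The best lower bound we know of is logarithmic \cite{BP20}.

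A similar gap occurs in geometry. Larman, Matou\v{s}ek, Pach and T\"or\H{o}csik \cite{LMPT94} showed that disjointness graphs of plane convex sets, and hence of segments, are unions of four comparability graphs, so that $\chi\le\omega^4$ (see also \cite{PTT21}). Pach and Tomon \cite{PT20} proved that the exponent $4$ is optimal for $x$-monotone curves. For straight segments, the best lower bound on the exponent known to us is about $1.47$, and comes from an arrangement of Kyn\v{c}l \cite{Kyn12}.

Adenwalla, Braunfeld, Sylvester and Zamaraev \cite{ABSZ24} proposed to study a graph by writing it as a Boolean combination of a few simpler graphs. They showed how $\chi$-binding functions pass from the constituents to the combination, and that the degree can be forced to grow with the number of constituents. In this paper we apply their approach to the two families above, which they do not treat. The only Boolean function we need is disjunction, and our simple graphs are comparability graphs.

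\paragraph{Twin-width.}
In Section~\ref{sec:upper} we show that every graph of twin-width at most $d$ is a union of $d+1$ comparability graphs. In Section~\ref{sec:lower} we construct graphs showing that this is nearly optimal. Together these results give, for all $d,m\ge1$,
\[
\binom{m+d-1}{d}\;\le\;\max\{\chi(G): \tww(G)\le d,\ \omega(G)\le m\}\;\le\; m^{d+1}
\]
(Theorem~\ref{th:tww}). This determines the $\chi$-exponent for twin-width $d$ up to an additive $1$. The upper bound is also a short new proof of the theorem of Bourneuf and Thomass\'e.

\paragraph{Rank-width and clique-width.}
Graphs of rank-width $k$ can have twin-width exponential in $k$, so they need a separate argument. We show that they are unions of $2k+1$ comparability graphs (Section~\ref{sec:upper-rw}). It follows that the $\chi$-exponents for rank-width $k$ and for clique-width $k$ are both $\Theta(k)$ (Theorem~\ref{th:rw}).

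\paragraph{Disjointness graphs of segments.}
In Section~\ref{sec:segments} we realize some of the graphs of Section~\ref{sec:lower} with straight segments. For grounded segments this gives the exact smallest $\chi$-binding function, $\binom{m+1}{2}$. For arbitrary segments it raises the lower bound on the exponent to $3$ (Theorem~\ref{th:segments}). We do not close the remaining gap between $3$ and $4$.

\section{Preliminaries}

This section fixes notation and recalls the definitions and the known results that we use. For a positive integer $k$ we write $[k]=\{1,\dots,k\}$.

\subsection{Graphs}

Graphs are finite, simple and have at least one vertex. We write $G(u,v)=1$ if $u$ and $v$ are adjacent in $G$, and $G(u,v)=0$ otherwise. A vertex $u\notin X$ is \emph{mixed} on a set $X$ if it has both a neighbor and a non-neighbor in $X$. The \emph{smallest $\chi$-binding function} of a hereditary class $\cX$ is
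\[
m\mapsto\max\{\chi(G):G\in\cX,\ \omega(G)\le m\}.
\]

\paragraph{Layouts.}
A \emph{layout} of $G$ is a rooted tree whose leaves are the vertices of $G$ and in which every inner node has a left and a right child. We write $V_y$ for the set of leaves below a node $y$, and $u\wedge v$ for the lowest common ancestor of two leaves $u,v$.

\paragraph{Width parameters.}
We use the following three parameters, none of which increases on taking induced subgraphs.
\begin{enumerate}
\item A \emph{contraction sequence} of $G$ starts with the partition of $V(G)$ into singletons and merges two parts at a time until one part is left. Two parts are \emph{red neighbors} if there is both an edge and a non-edge between them. The \emph{width} of the sequence is the largest number of red neighbors that any part has at any time. The \emph{twin-width} $\tww(G)$ is the least width of a contraction sequence.

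\item The \emph{rank-width} $\rw(G)$ is the least $k$ for which $G$ has a layout such that, for every node $a$, the adjacency matrix with rows $V_a$ and columns $V(G)\setminus V_a$ has rank at most $k$ over $\mathbb F_2$.

\item The \emph{clique-width} $\cw(G)$ is the least number of labels needed to build $G$ by four operations: creating a labeled vertex, taking a disjoint union, joining all vertices of one label to all vertices of another, and changing one label into another.
\end{enumerate}

\begin{theorem}[\cite{OS06}]\label{th:OS}
Every graph $G$ satisfies $\rw(G)\le\cw(G)$.
\end{theorem}

\paragraph{Disjointness graphs.}
The \emph{disjointness graph} of a family of sets has the sets as vertices, two being adjacent if they are disjoint. A family of non-vertical segments is \emph{grounded} if all left endpoints lie on one vertical line. The next theorem is proved in \cite{PT20} for the larger class of grounded $x$-monotone curves.

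\begin{theorem}[\cite{PT20}]\label{th:PT}
If $G$ is the disjointness graph of a grounded family of segments, then $\chi(G)\le\binom{\omega(G)+1}{2}$.
\end{theorem}

\subsection{Unions of graphs}

A graph $G$ is the \emph{union} of graphs $G_1,\dots,G_p$ on the same vertex set if $E(G)=E(G_1)\cup\dots\cup E(G_p)$. A \emph{comparability graph} is a graph whose edges are the comparable pairs of a partial order. We need the following special case of the product bound for unions (\cite[Proposition 5.1(a)]{Gya87}; see also \cite[Section 5.1]{ABSZ24}).

\begin{lemma}\label{lem:product}
If $G$ is a union of $p$ comparability graphs, then $\chi(G)\le\omega(G)^p$.
\end{lemma}
\begin{proof}
For each of the $p$ orders, record the size of a longest chain with top element $v$. Chains are cliques of $G$, so $v$ receives a vector in $[\omega(G)]^p$. Adjacent vertices are comparable in some order, so their vectors differ.
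\end{proof}

\section{Graphs of small width as unions of comparability graphs}\label{sec:upper}

This section contains the upper bounds. In Section~\ref{sec:load} we show how a suitable layout splits a graph into few comparability graphs. We then find such layouts for graphs of bounded twin-width (Section~\ref{sec:upper-tww}) and of bounded rank-width (Section~\ref{sec:upper-rw}).

\subsection{General graphs}\label{sec:load}

We sort the edges according to the lowest common ancestor of their ends. This idea also appears in \cite{BT25}, where edges are split by the parity of the depth of that ancestor in a delayed decomposition. Here we color the nodes greedily instead.

\begin{definition}
Fix a layout of $G$. If $x$ is a proper ancestor of an inner node $y$, let $W(x,y)$ be the set of leaves below the child of $x$ whose subtree does not contain $y$. We say that $x$ \emph{disturbs} $y$ if some vertex of $W(x,y)$ is mixed on $V_y$. The \emph{load} of the layout is the largest number of nodes disturbing a single inner node.
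\end{definition}

\begin{lemma}\label{lem:load}
If $G$ has a layout of load at most $t$, then $G$ is a union of $t+1$ comparability graphs.
\end{lemma}
\begin{proof}
Working from the root downwards, give each inner node $y$ a color $c(y)\in[t+1]$ that differs from the colors of all nodes disturbing $y$. Let $<$ be the left-to-right order of the leaves. For $i\in[t+1]$, write $u\prec_i v$ if
\[
u<v,\qquad uv\in E(G),\qquad c(u\wedge v)=i.
\]
Every edge belongs to one of these relations, so it suffices to show that each $\prec_i$ is transitive.

Suppose that $u\prec_i v\prec_i w$, and put $x=u\wedge v$ and $y=v\wedge w$. The leaf $v$ lies below the right child of $x$ and below the left child of $y$. Hence $x\ne y$, and one of these nodes is a proper ancestor of the other. Since they have the same color, the higher one does not disturb the lower one.

If $x$ is the higher node, then $u\in W(x,y)$, so $u$ is not mixed on $V_y$. As $v,w\in V_y$ and $uv$ is an edge, $uw$ is an edge, and $u\wedge w=x$. If $y$ is the higher node, then $w\in W(y,x)$, so $w$ is not mixed on $V_x$. As $u,v\in V_x$ and $vw$ is an edge, $uw$ is an edge, and $u\wedge w=y$. In both cases $u\prec_i w$.
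\end{proof}

\subsection{Twin-width}\label{sec:upper-tww}

For twin-width, the contraction sequence itself provides the layout.

\begin{theorem}\label{th:upper-tww}
Every graph of twin-width at most $d$ is a union of $d+1$ comparability graphs.
\end{theorem}
\begin{proof}
Take a contraction sequence of width at most $d$. Form the layout whose nodes are the parts occurring in the sequence, the children of a part being the two parts merged to create it. By Lemma~\ref{lem:load}, it is enough to show that the load is at most $d$.

Let $y$ be an inner node and consider the partition just after $V_y$ is created. Suppose that $x$ disturbs $y$. Let $u\in W(x,y)$ be mixed on $V_y$, and let $U$ be the current part containing $u$. Then $U$ is a red neighbor of $V_y$. The node $U$ lies on the path from $u$ to the root, and it lies strictly below $x$ because $U\cap V_y=\emptyset$. Thus $U\subseteq W(x,y)$.

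The sets $W(x,y)$ for different $x$ are disjoint, so different disturbing nodes give different red neighbors of $V_y$. Hence at most $d$ nodes disturb $y$.
\end{proof}

\subsection{Rank-width and clique-width}\label{sec:upper-rw}

A layout witnessing small rank-width may have large load. We replace it by a decision tree that examines adjacencies one at a time.

\begin{theorem}\label{th:upper-rw}
Every graph of rank-width or clique-width at most $k$ is a union of $2k+1$ comparability graphs.
\end{theorem}
\begin{proof}
By Theorem~\ref{th:OS}, we may assume that $G$ has a layout $T$ witnessing $\rw(G)\le k$. Fix a linear order of $V(G)$. We assign a binary word to each vertex $v$ by walking in $T$ from the root to $v$. In the \emph{round} in which we move from a node $a$ to its child $b$, with sibling $b'$, we append
\begin{enumerate}
\item a \emph{side bit}, recording whether $b$ is the left or the right child of $a$; and then
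\item the \emph{adjacency bits} $G(v,u)$ for all $u\in V_{b'}$, in the fixed order.
\end{enumerate}
If the words of two vertices have a common prefix, then their walks agree so far, and their next bits answer the same question. The words of distinct vertices $v,v'$ differ no later than at the side bit recorded at their lowest common ancestor in $T$. In particular, no word is a prefix of another.

Let $S$ be the prefix tree of the words, with all nodes that have a single child suppressed. This is a layout of $G$. Each inner node $y$ of $S$ corresponds to a prefix, $V_y$ consists of the vertices whose words have this prefix, and $y$ splits $V_y$ according to the next bit. We call $y$ a \emph{side node} or an \emph{adjacency node} according to the type of that bit. We show that $S$ has load at most $2k$, which suffices by Lemma~\ref{lem:load}.

We start with a counting fact. Let $a$ be a node of $T$, let $v\in V_a$, and let $x_1,\dots,x_p$ be adjacency nodes on the path of $S$ from the root to $v$, in this order. Suppose that each $x_i$ tests adjacency to a vertex $u_i\notin V_a$, and that the child of $x_i$ not leading to $v$ has a leaf $v_i\in V_a$ below it. Then
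\begin{equation}\label{eq:rank}
p\le k.
\end{equation}
Indeed, over $\mathbb F_2$ the sum $G(v_i,u_\ell)+G(v,u_\ell)$ equals $0$ for $\ell<i$ and $1$ for $\ell=i$. So, in the matrix with rows $V_a$ and columns $V(G)\setminus V_a$, adding the row of $v$ to the rows of $v_1,\dots,v_p$ gives $p$ linearly independent vectors.

Now fix an inner node $y$ of $S$ and a vertex $v\in V_y$. Let $a$ be the node of $T$ at which the round of $y$ starts. Then $V_y\subseteq V_a$. Adjacency to every vertex outside $V_a$ was tested in earlier rounds, so no such vertex is mixed on $V_y$. Hence, if $x$ disturbs $y$, then $W(x,y)$ meets $V_a$.

Consider first the disturbing nodes from earlier rounds. None of them is a side node, because all vertices of $V_a$ have the same side bits in those rounds. Each therefore tests adjacency to a vertex outside $V_a$, and by \eqref{eq:rank} there are at most $k$ of them.

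It remains to count the proper ancestors of $y$ in the round of $y$. There are none if $y$ is a side node. Otherwise $V_y\subseteq V_b$ for a child $b$ of $a$, and at most one of these ancestors is a side node. The others, and $y$ itself, test adjacency to vertices outside $V_b$ and have all their leaves in $V_b$. By \eqref{eq:rank} applied to $b$, there are at most $k$ such nodes, counting $y$. In total, at most $k+1+(k-1)=2k$ nodes disturb $y$.
\end{proof}

\section{Lower bounds on \texorpdfstring{$\chi$}{chi}-binding functions}\label{sec:lower}

We now show that the number of comparability graphs used above is the right measure of the degree. In Section~\ref{sec:construction} we define an operation whose iteration raises the degree by one. In Sections~\ref{sec:lower-tww} and~\ref{sec:lower-cw} we show that this costs one unit of twin-width and at most two units of clique-width.

\subsection{The construction}\label{sec:construction}

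The operation forces one new color at a time and branches over the vertex that receives it. This principle is familiar from Zykov's graphs \cite{Zyk49}, from twincut graphs \cite{Twincut}, and from the constructions that Krawczyk and Walczak \cite{KW17} derive from on-line coloring games.

\begin{definition}
Let $H$ and $F$ be graphs. We define graphs $Z_t=Z_t(H,F)$, some of whose vertices are \emph{marked}.
\begin{enumerate}
\item $Z_0$ is a copy of $F$ with all vertices marked.
\item $Z_{t+1}$ consists of an unmarked copy of $H$, called the \emph{top copy}, and a separate copy $Z^z$ of $Z_t$ for each vertex $z$ of the top copy. Each $z$ is joined to all marked vertices of $Z^z$.
\end{enumerate}
We write $H*F$ for $Z_{\chi(H)}$ with the marks forgotten.
\end{definition}

\begin{lemma}\label{lem:star}
For all graphs $H$ and $F$,
\[
\omega(H*F)\le\max\{\omega(H),\,\omega(F)+1\}\qquad\text{and}\qquad\chi(H*F)\ge\chi(H)+\chi(F).
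\]
\end{lemma}
\begin{proof}
The unmarked vertices of $Z_t$ induce disjoint copies of $H$, and the marked vertices induce disjoint copies of $F$. A marked vertex has at most one neighbor in each copy of $H$. So a clique either lies in a copy of $H$, or consists of a clique in a copy of $F$ and at most one further vertex.

Let $q=\chi(H)$ and fix a proper coloring of $Z_q$. Choose a vertex $z_1$ in the top copy. For $i=2,\dots,q$, choose $z_i$ in the top copy of $Z^{z_{i-1}}$ with a color different from those of $z_1,\dots,z_{i-1}$. This is possible because every copy of $H$ receives at least $q$ colors. Now $Z^{z_q}$ is a copy of $F$, and all of its vertices are adjacent to each of $z_1,\dots,z_q$. It therefore uses $\chi(F)$ further colors.
\end{proof}

For positive integers $j$ and $m$, define
\[
L(1,m)=K_m,\qquad L(j,1)=K_1,\qquad L(j,m)=L(j-1,m)*L(j,m-1)\quad(j,m\ge2).
\]

\begin{lemma}\label{lem:L}
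We have $\omega(L(j,m))\le m$ and $\chi(L(j,m))\ge\binom{m+j-1}{j}$.
\end{lemma}
\begin{proof}
Both statements are clear if $j=1$ or $m=1$. In general they follow by induction from Lemma~\ref{lem:star} and the identity $\binom{m+j-2}{j-1}+\binom{m+j-2}{j}=\binom{m+j-1}{j}$.
\end{proof}

\subsection{Twin-width}\label{sec:lower-tww}

\begin{lemma}\label{lem:tww-star}
For all graphs $H$ and $F$ we have $\tww(H*F)\le\max\{\tww(F),\,\tww(H)+1,\,3\}$. If $H$ is complete, then $\tww(H*F)\le\max\{\tww(F),\,2\}$.
\end{lemma}
\begin{proof}
Let $D$ be the claimed bound. We show by induction on $t$ that the marked vertices of $Z_t$ can be contracted to one part, and the unmarked vertices to another, with width at most $D$ and without ever merging a marked part with an unmarked one. One more merge then completes the sequence. For $t=0$, use an optimal sequence for $F$.

In $Z_{t+1}$, first run the inductive sequence in each copy $Z^z$. All marked vertices of $Z^z$ have the same neighbors outside $Z^z$, and so do all unmarked vertices. Thus red neighbors arise only within a copy, and the width is at most $D$. Let $M_z$ and $U_z$ be the resulting marked and unmarked parts of $Z^z$. (If $t=0$, there is no part $U_z$, and the merges involving it below are skipped.) For a set $A$ of vertices of the top copy, put
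\[
M_A=\bigcup_{z\in A}M_z,\qquad U_A=\bigcup_{z\in A}U_z.
\]

Next follow an optimal contraction sequence of $H$ on the top copy, maintaining the parts $A$, $M_A$, $U_A$ for each of its current parts $A$. The only edges leaving $M_A$ go to $A$ and $U_A$, and the only edges leaving $U_A$ go to $M_A$. When the sequence for $H$ merges $A$ and $B$, we merge
\[
U_A\text{ with }U_B,\qquad\text{then }M_A\text{ with }M_B,\qquad\text{then }A\text{ with }B.
\]
At all times, a $U$-part has at most two red neighbors and an $M$-part has at most three. A part of the top copy has at most $\tww(H)$ red neighbors in the top copy and at most one outside it. So the width is at most $D$.

If $H$ is complete, we instead merge $A$ with $B$ first, then $U_A$ with $U_B$, and then $M_A$ with $M_B$. No two parts of the top copy are red neighbors, so every part has at most two red neighbors at all times.

In either case, at most three parts remain at the end. Merging the top copy with the $U$-part completes the induction step.
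\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{th:tww}
Let $d\ge1$, and let $f_d$ be the smallest $\chi$-binding function of the class of graphs of twin-width at most $d$. Then, for all $m\ge 1$,
\[
\binom{m+d-1}{d}\le f_d(m)\le m^{d+1}.
\]
In particular, the $\chi$-exponent of this class lies between $d$ and $d+1$.
\end{theorem}
\begin{proof}
The upper bound follows from Theorem~\ref{th:upper-tww} and Lemma~\ref{lem:product}. For the lower bound, by Lemma~\ref{lem:L} it suffices to show that $\tww(L(j,m))\le j$ for all $j$ and $m$.

Complete graphs have twin-width $0$, which covers the cases $j=1$ and $m=1$. For $j=2$, apply the second part of Lemma~\ref{lem:tww-star} and induction on $m$. For $j\ge3$, the first part and induction give $\tww(L(j,m))\le\max\{j,\,(j-1)+1,\,3\}=j$.
\end{proof}

By Lemma~\ref{lem:product}, the same graphs show that Theorem~\ref{th:upper-tww} is optimal up to one constituent.

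\begin{corollary}
For $d\ge1$, the least $p$ such that every graph of twin-width at most $d$ is a union of $p$ comparability graphs is $d$ or $d+1$.
\end{corollary}

\subsection{Rank-width and clique-width}\label{sec:lower-cw}

\begin{lemma}\label{lem:cw-star}
For all graphs $H$ and $F$ we have $\cw(H*F)\le\max\{\cw(F),\,\cw(H)+2\}$.
\end{lemma}
\begin{proof}
Let $k$ be the claimed bound. We build $Z_t$ with labels in $[k]$ so that, at the end, marked vertices have label $k-1$ and unmarked vertices have label $k$. For $t=0$, build $F$ and change all labels to $k-1$.

For $Z_{t+1}$, take an expression for $H$ with labels in $[k-2]$. Wherever it creates a vertex $z$ with label $i$, take instead the disjoint union of this vertex and a copy of $Z_t$, and join label $i$ to label $k-1$. The remaining joins and relabelings of the expression do not involve the labels $k-1$ and $k$, so they build the top copy without affecting the copies of $Z_t$. Finally, change all labels in $[k-2]$ to $k$.
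\end{proof}

\begin{theorem}\label{th:rw}
Let $k\ge2$, and let $\cX$ be the class of graphs of rank-width at most $k$ or the class of graphs of clique-width at most $k$. Then the $\chi$-exponent of $\cX$ lies between $\lfloor k/2\rfloor$ and $2k+1$.
\end{theorem}
\begin{proof}
The upper bound follows from Theorem~\ref{th:upper-rw} and Lemma~\ref{lem:product}. Complete graphs have clique-width at most $2$, so Lemma~\ref{lem:cw-star} and induction give $\cw(L(j,m))\le2j$. By Theorem~\ref{th:OS}, the graphs $L(\lfloor k/2\rfloor,m)$ all belong to $\cX$, and Lemma~\ref{lem:L} gives the lower bound.
\end{proof}

\section{Disjointness graphs of segments}\label{sec:segments}

In this section we draw $L(2,m)$ and $L(3,m)$ with segments. We first pass to the dual plane (Section~\ref{sec:models}), and then carry out the operation $*$ there (Section~\ref{sec:realize}). Informally, each end of the segments supports one round of the construction.

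\subsection{Models in the dual plane}\label{sec:models}

The \emph{tilt} of two distinct points $p=(s,h)$ and $p'=(s',h')$ is
\[
\tau(p,p')=\frac{s'-s}{h'-h},
\]
with $\tau(p,p')=\infty$ if $h=h'$. We call $h$ the \emph{height} of $p$.

A \emph{model} of a graph $G$ assigns to each vertex $v$ a point $p_v=(s_v,h_v)$ and an open interval $J_v=(-\lambda_v,\rho_v)$ with $\lambda_v,\rho_v>0$, such that the points are distinct and
\[
uv\in E(G)\quad\Longleftrightarrow\quad\tau(p_u,p_v)\in J_u\cup J_v.
\]
The tilt of an edge is the tilt of its two points. If $\alpha\neq0$ and $\beta>0$, then applying $(s,h)\mapsto(\alpha s+s_0,\beta h+h_0)$ to the points and multiplying the intervals by $\alpha/\beta$ gives another model of $G$. The signs of all finite tilts are kept if $\alpha>0$ and reversed if $\alpha<0$.

\begin{lemma}\label{lem:model}
A graph with a model is the disjointness graph of a family of segments. If every edge has non-negative tilt, then the family can be chosen grounded.
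\end{lemma}
\begin{proof}
Represent $v$ by the segment $\{(x,\,h_v-s_vx):-1/\lambda_v\le x\le1/\rho_v\}$, and let $\tau=\tau(p_u,p_v)$. If $\tau=0$, then the segments of $u$ and $v$ lie on distinct parallel lines, and $\tau\in J_u$. If $\tau=\infty$, then they meet at $x=0$, and $\tau\notin J_u\cup J_v$. Otherwise their lines cross at $x=1/\tau$, and the crossing point lies on the segment of $v$ if and only if $\tau\notin J_v$; likewise for $u$. So the segments are disjoint exactly when $\tau\in J_u\cup J_v$.

If every edge has non-negative tilt, then replacing all $\lambda_v$ by their minimum does not change the graph. It places all left endpoints on one vertical line.
\end{proof}

\subsection{Realizing the construction}\label{sec:realize}

\begin{lemma}\label{lem:geo}
Suppose that $H$ has a model in which every edge has non-negative tilt, and that $F$ has a model. Then $H*F$ has a model with the following property. The tilt of each edge inside a copy of $H$ or $F$ has the same sign (negative, zero or positive) as in the given model, and every other edge has negative tilt.
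\end{lemma}
\begin{proof}
We prove by induction on $t$ that, for every $\eps>0$, the graph $Z_t$ has a model with the stated signs in which
\begin{enumerate}
\item[(i)] $|h_v-1|<\eps$ for marked $v$, and $|h_v|<\eps$ for unmarked $v$;
\item[(ii)] $|s_v|<\eps$ and $J_v\subseteq(-\eps,\eps)$ for all $v$.
\end{enumerate}
Once (i) holds, (ii) is obtained by applying $(s,h)\mapsto(\alpha s,h)$ with a small $\alpha>0$. For $t=0$, we obtain (i) by scaling and translating the model of $F$. We now construct a model of $Z_{t+1}$ satisfying (i).

\medskip\noindent
\textbf{Placing the top copy.}
Stretch the model of $H$ horizontally until no two of its points have tilt in $[-2,0)$. Since all edges have non-negative tilt, the numbers $\lambda_z$ may now be replaced by arbitrary numbers in $(0,2]$ without changing the graph. Let $R\ge2$ be an upper bound on all $\rho_z$, and put $\delta=\min\{\eps/2,\,1/(20R)\}$. By a homothety and a translation, which change neither tilts nor intervals, move all points into $[-\delta,\delta]^2$.

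\medskip\noindent
\textbf{Finding a private point for each vertex.}
For $z\in V(H)$, let $\mu_z=(1+s_z)/(1-h_z)$, so that $\tau(p_z,(-1,1))=-\mu_z$ and $1/2<\mu_z<3/2$. The numbers $\mu_z$ are distinct, since $\mu_z=\mu_{z'}$ would give $\tau(p_z,p_{z'})=-\mu_z\in[-2,0)$. For a small $\kappa>0$, set
\[
\lambda_z=\mu_z-\frac{\kappa\mu_z^2}{1-h_z},\qquad b_z(\eta)=s_z-\lambda_z(\eta-h_z),\qquad\eta_z=1+2\kappa\mu_z.
\]
Then $b_z(1)=-1+\kappa\mu_z^2$. Hence, for all $z,z'\in V(H)$,
\[
b_{z'}(\eta_z)=-1+\kappa\bigl((\mu_{z'}-\mu_z)^2-\mu_z^2\bigr)+O(\kappa^2).
\]
Fix $\kappa$ so small that, for every $z$, we have $\lambda_z\in(0,2)$, $|\eta_z-1|<\eps/2$, $|b_z(\eta_z)+1|<1/10$, and $b_z(\eta_z)<b_{z'}(\eta_z)$ for all $z'\ne z$. Choose distinct numbers $\sigma_z$ with $|\sigma_z+1|<1/10$ and
\[
b_z(\eta_z)<\sigma_z<b_{z'}(\eta_z)\qquad\text{for all }z'\ne z,
\]
and let $q_z=(\sigma_z,\eta_z)$. By the definition of $b_z$,
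\begin{equation}\label{eq:private}
-\lambda_z<\tau(p_z,q_z)<0,\qquad\text{and}\qquad\tau(p_{z'},q_z)<-\lambda_{z'}\quad\text{for }z'\ne z.
\end{equation}

\medskip\noindent
\textbf{Placing the copies of $Z_t$.}
Take a model of $Z_t$ satisfying (i) and (ii) with a parameter $\eps'$. Represent $Z^z$ by its image under $(s,h)\mapsto(\sigma_z+s,\,\eta_zh)$. As $\eps'\to0$, the marked points of $Z^z$ tend to $q_z$, its unmarked points tend to $(\sigma_z,0)$, and its intervals shrink to $\{0\}$. For small enough $\eps'$, all points are distinct and (i) holds with parameter $\eps$. Pairs within the top copy or within one $Z^z$ are represented correctly. For small enough $\eps'$, so are the three remaining kinds of pairs.
\begin{enumerate}
\item Let $z'$ be in the top copy and let $u\in Z^z$ be marked. The tilt $\tau(p_{z'},p_u)$ is close to $\tau(p_{z'},q_z)$, so it is negative and lies outside $J_u$. By \eqref{eq:private}, it lies in $J_{z'}$ if and only if $z'=z$.

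\item Let $z'$ be in the top copy and let $u\in Z^z$ be unmarked. Their first coordinates differ by at least $1/2$ and their heights by at most $2\delta$. So their tilt has absolute value at least $1/(4\delta)>R$, and lies in neither interval.

\item Let $u\in Z^z$ and $u'\in Z^{z'}$ with $z\ne z'$. The difference of their first coordinates tends to $\sigma_z-\sigma_{z'}\ne0$, while their heights stay bounded. So their tilt is bounded away from $0$, and lies in neither interval.
\end{enumerate}
Thus we have a model of $Z_{t+1}$. All maps used keep the signs of tilts, and the new edges have negative tilt.
\end{proof}

\begin{theorem}\label{th:segments}
The smallest $\chi$-binding function for disjointness graphs of grounded segments is $\binom{m+1}{2}$. The smallest $\chi$-binding function for disjointness graphs of arbitrary segments in the plane is at least $\binom{m+2}{3}$.
\end{theorem}
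\begin{proof}
Points on a vertical line give a model of $K_m$ in which all tilts are zero. Since $L(2,m)=K_m*L(2,m-1)$, Lemma~\ref{lem:geo} and induction on $m$ give a model of $L(2,m)$ in which every edge has non-positive tilt. After the reflection $s\mapsto-s$, every edge has non-negative tilt. By Lemma~\ref{lem:model}, $L(2,m)$ is the disjointness graph of grounded segments. The first statement now follows from Lemma~\ref{lem:L} and Theorem~\ref{th:PT}.

The reflected model also allows $L(2,m)$ to play the role of $H$ in Lemma~\ref{lem:geo}. As $L(3,m)=L(2,m)*L(3,m-1)$, induction on $m$ gives a model of $L(3,m)$. The second statement follows from Lemmas~\ref{lem:model} and~\ref{lem:L}.
\end{proof}

\section{Conclusions}

Writing a graph as a union of comparability graphs gives the correct growth of the $\chi$-exponent for twin-width, rank-width and clique-width. For twin-width it gives the exponent itself up to an additive $1$.

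Some gaps remain. We do not know whether the $\chi$-exponent for twin-width $d$ is always exactly $d$. For rank-width and clique-width, our upper and lower bounds differ by a factor of about $4$.

For segments, the exponent lies between $3$ and $4$. The proof of Theorem~\ref{th:segments} uses one end of the segments to build $L(2,m)$ and the other to build $L(3,m)$, so a quartic example would need a further idea. On the other hand, an upper bound $\chi=O(\omega^3)$ would imply that every family of $n$ segments contains $\Omega(n^{1/4})$ members that are pairwise intersecting or pairwise disjoint, improving the bound $n^{1/5}$ of \cite{LMPT94}.

\end{document}
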